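# Counting perfect binary codes and Latin hypercubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of perfect binary codes of length $n-1=2^m-1$ is $2^{(1+o(1))2^{n/2}/n}$. Vasil'ev's lower bound of 1962 is therefore asymptotically sharp in the exponent. The best previous upper bounds had the form $2^{2^{n-o(n)}}$. We also prove that, for every even $k$, the number of $n$-ary quasigroups of order $k$ is $2^{(1+o(1))(k/2)^n}$, which was known only for $k\le 4$. In both cases, almost every object is almost entirely tiled by smallest switching components.

## 1. Introduction

Logarithms are to base 2.

A *perfect code* of length $n-1$ is a subset of $\{0,1\}^{n-1}$ such that the Hamming balls of radius 1 around its words partition the space. Such codes exist exactly when $n$ is a power of 2. Let $B(n-1)$ be their number. Adding a parity bit gives a bijection with *extended perfect codes*. These are the sets $C$ of even-weight words of length $n$ such that every odd-weight word is at distance 1 from exactly one word of $C$.

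An *$n$-ary quasigroup*, or *Latin hypercube*, of order $k$ is a map $[k]^n\to[k]$ that is bijective in each variable. Let $Q(n,k)$ be their number.

### Previous results

**Perfect codes.** Vasil'ev [12] proved $\log B(n-1)\ge 2^{n/2}/n$. Later constructions improve only the lower-order terms of this bound. The best is due to Krotov and Avgustinovich [4], who conjectured that their count is asymptotically exact.

In the other direction, Avgustinovich [1] proved
$$\log B(n-1)\le 2^{\,n-\frac32\log n+\log\log(en)}.$$
A later bound of Sapozhenko also has the form $2^{n-o(n)}$; see [5]. Potapov's book of September 2026 [9] lists it as a well-known open problem to prove any bound on the number of perfect codes below $2^{2^{n-o(n)}}$.

**Quasigroups.** Order 4 is well understood. Potapov and Krotov [10] proved $Q(n,4)\sim 3^{n+1}2^{2^n+1}$ by showing that almost all such quasigroups are semilinear, and so are tiled by subcubes of order 2. Gorkunov, Krotov and Potapov [3] used the structure theory of order 4 to find the extreme sizes of autotopy groups.

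For $k\ge5$, the recorded bounds are
$$\log Q(n,k)\le c_k(k-2)^n,\qquad 
\log Q(n,k)\ge\begin{cases}(k/2)^n,&k\text{ even},\\ \big((k-1)(k-3)/4\big)^{n/2},&k\text{ odd},\end{cases}$$
with a slightly better lower bound for $k=5$; see [5, 6, 11]. Potapov and Krotov [11, Problem 2] asked whether the exponential growth rate of $\log Q(n,k)$ is at most $k/2$.

The Brégman-type theorem of Linial and Luria [7], proved with a view to fixed $n$ and growing $k$, in fact implies $\log Q(n,k)\le(k-1)(k/2)^n$. This consequence seems to have gone unnoticed. We regard it as the bound to beat.

### New results

Put $\varepsilon_n=2^{-n^{1/200}}$. We have not tried to optimize this error term.

**Theorem 1.** For every $n=2^m\ge4$ we have $\log B(n-1)\le 2^{n/2}$. For all sufficiently large $n=2^m$,
$$\frac{2^{n/2}}{n}\le \log B(n-1)\le(1+\varepsilon_n)\frac{2^{n/2}}{n}.$$
The logarithm of the number of partitions of $\{0,1\}^{n-1}$ into perfect codes is $(1+o(1))2^{n/2-1}$.

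**Theorem 2.** For all sufficiently large $n$ and all $3\le k\le 2^{n^{1/200}}$,
$$\log Q(n,k)\le(1+\varepsilon_n)(k/2)^n .$$
In particular, $\log Q(n,k)\sim(k/2)^n$ for every fixed even $k$.

A *subcube of order 2* of a Latin hypercube is a product of $n$ two-element sets on which it takes only two values.

A *linear component* of an extended perfect code $C$ is a subset of $C$ of the following form. Take a word and a partition of the coordinates into pairs, and form all words obtained by flipping an even number of the pairs. These are the sets switched in Vasil'ev's construction.

**Theorem 3.** For sufficiently large $n$, each of the following holds with probability at least $1-\varepsilon_n$.

1. In a uniformly random extended perfect code of length $n=2^m$, all but an $\varepsilon_n$-fraction of the codewords lie in exactly one linear component.
2. In a uniformly random $n$-dimensional Latin hypercube of even order $4\le k\le2^{n^{1/200}}$, all but an $\varepsilon_n$-fraction of the cells lie in exactly one subcube of order 2.

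Theorem 1 proves the logarithmic form of the Krotov–Avgustinovich conjecture. We do not prove their exact asymptotic formula, and we do not determine the growth rate of $\log Q(n,k)$ for odd $k\ge5$.

### Method

We treat all these objects as proper colorings of a graph and reveal them in a random lexicographic order. The use of this order comes from Linial and Luria [7]. It gives the correct exponential order of the logarithm, but loses a factor of about the number of colors (Section 2).

We remove that factor in three steps.

- If a wrong color is still possible at a vertex $x$, then the coloring near $x$ almost always resembles a two-colored cube.
- If there is a second such cube through $x$, its revealed part predicts the color of $x$.
- These predictions are very rarely wrong.

## 2. Colorings and random orders

### The two graphs

Let $\Gamma$ be one of the following graphs on a set $V$ of words of length $n$. Two words are adjacent when their Hamming distance is $h$.

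- **Case $h=1$.** Here $V=[k]^n$ with $k\ge3$, and $q=k$. A *move* applies a transposition of two symbols in one coordinate.
- **Case $h=2$.** Here $n=2^m\ge4$, the set $V$ consists of the odd-weight binary words, and $q=n$. A *move* flips two coordinates, and we identify it with that pair.

Put $d=n/h$. Each move $e$ is an involutive automorphism $x\mapsto x^e$ of $\Gamma$, supported on $h$ coordinates. It is a move *at* $x$ if $x^e\ne x$. Two moves *meet* if their supports intersect; otherwise they are *disjoint*. For a set $T$ of disjoint moves, $x^T$ is the result of applying all of them to $x$. We will often use the following fact.

> $(*)$ Two distinct moves at $x$ that meet lead to adjacent vertices.

A *coloring* always means a proper coloring $f:V\to[q]$. For $b\ne f(x)$, let
$$M_f(x,b)=\{e: f(x^e)=b\}.$$
For each coordinate $i$, the vertex $x$ and its neighbors that differ from it at $i$ form a clique of size $q$. This clique contains every color once. Hence $M_f(x,b)$ consists of $d$ moves whose supports partition $[n]$.

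### The three families

Let $\mathcal F$ be one of the following families.

- $\mathcal F_{\rm Lat}$ is the set of all colorings for $h=1$. These are the Latin hypercubes.
- $\mathcal F_{\rm part}$ is the set of all colorings for $h=2$. Deleting the last coordinate identifies these with the ordered partitions of $\{0,1\}^{n-1}$ into perfect codes.
- $\mathcal F_{\rm code}$ is the set of colorings $f_C$, where $C$ is an extended perfect code and $f_C(x)$ is the coordinate in which $x$ differs from its nearest codeword.

The map $f_C$ is a proper coloring because no two codewords are at distance 2. It determines $C$, so $|\mathcal F_{\rm code}|=B(n-1)$.

For $f\in\mathcal F_{\rm code}$ and $i\ne j$,
$$f(y)=i\iff f(y^{\{i,j\}})=j, \tag{1}$$
since both sides say that the same word lies in $C$. This has the following consequence.

> $(**)$ Let $f,g\in\mathcal F_{\rm code}$ with $f(y)\neq g(y)$. The move $\{f(y),g(y)\}$ belongs to both $M_f(y,g(y))$ and $M_g(y,f(y))$. Every move containing $f(y)$ or $g(y)$ leads from $y$ to a vertex where $f$ and $g$ differ.

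Define $\pi=2^{-d}$ for $\mathcal F_{\rm Lat}$ and $\mathcal F_{\rm part}$, and $\pi=2^{-d}/d$ for $\mathcal F_{\rm code}$. For the three families, $\pi|V|$ equals $(k/2)^n$, $2^{n/2-1}$ and $2^{n/2}/n$, respectively.

### Lower bounds

Call the cube $\{x^T:T\subseteq M_f(x,b)\}$ a *switch* of $f$ if $f$ takes only two values on it. Each vertex of a switch has all its neighbors of the other color inside the switch. So the two colors can be exchanged, independently on disjoint switches.

For even $k$, the sum function of the group $\mathbb Z_{k/2}\times\mathbb Z_2$ is tiled by switches. For $h=2$, index the coordinates by $\mathbb F_2^m$ and color $x$ by $\sum_{i:x_i=1}i$. For a fixed $s\ne0$, the moves $\{i,i+s\}$ then tile $V$ by switches. Together with Vasil'ev's bound, this gives the known estimates
$$\log|\mathcal F|\ge\pi|V|\qquad(\text{with $k$ even in the case of }\mathcal F_{\rm Lat}). \tag{2}$$

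### The random order

Give each coordinate $i$ a uniform priority $\rho_i\in[0,1]$ and a uniformly random linear order $<_i$ on the symbols, all independently. A smaller $\rho_i$ means a *more significant* coordinate. Write $y\prec z$ if $y_i<_iz_i$ at the most significant coordinate $i$ where $y$ and $z$ differ.

Fix a vertex $x$. A move $e$ at $x$ is *up* if $x\prec x^e$, and *down* otherwise.

For $h=2$, call a coordinate $i$ *positive* if $x_i$ comes first in $<_i$, and *negative* otherwise. The more significant coordinate of a move is its *leader*, and the other is its *follower*. A move is up exactly when its leader is positive.

Let $f\in\mathcal F$ and $b\ne a=f(x)$. The pair $(x,b)$ is *open for $f$* if some $g\in\mathcal F$ agrees with $f$ at all vertices before $x$ and has $g(x)=b$.

Let $A=A(f,x,b)$ be the event that all moves of $M_f(x,b)$ are up. These moves are disjoint, so $\mathbb P(A)=2^{-d}$. For $\mathcal F_{\rm code}$, let $E$ be the event that $A$ holds and all moves containing $a$ or $b$ are up. For the other two families, let $E=A$.

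**Lemma 4.** If $(x,b)$ is open for $f$, then $E$ holds. Moreover, $\mathbb P(E)\le\pi$.

*Proof.* Let $g$ witness that $(x,b)$ is open. If some $e\in M_f(x,b)$ were down, then $g(x^e)=f(x^e)=b=g(x)$, which is impossible. So $A$ holds. For $\mathcal F_{\rm code}$, the rest of $E$ follows from $(**)$.

It remains to show that $\mathbb P(E\mid A)\le1/d$ for $\mathcal F_{\rm code}$. Given $A$, the priorities and the signs of the $d$ followers in $M_f(x,b)$ are still independent and uniform. The move $\{a,b\}$ lies in $M_f(x,b)$. Let its follower $v$ be the $j$-th most significant follower, so that $j$ is uniform on $[d]$.

Under $E$, every move that pairs $v$ with another follower is up. If $j<d$, this forces the first $j$ followers to be positive. If $j=d$, it forces the first $d-1$ to be positive. Hence
$$\mathbb P(E\mid A)\le\frac1d\Big(\sum_{j=1}^{d-1}2^{-j}+2^{-(d-1)}\Big)=\frac1d.\qquad\square$$

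By Kraft's inequality, every prefix-free binary encoding of $\mathcal F$ has average length at least $\log|\mathcal F|$. This already gives a strong bound.

**Proposition 5.** $\log|\mathcal F|\le(q-1)\pi|V|$. In particular, $\log B(n-1)\le2^{n/2}$.

*Proof.* Fix the order and describe $f$ one vertex at a time. If $t$ pairs $(x,b)$ are open at $x$, then exactly $t+1$ colors at $x$ are consistent with the earlier values. So $\lceil\log(t+1)\rceil\le t$ bits specify $f(x)$. Thus $\log|\mathcal F|$ is at most the average over $f$ of the number of open pairs. Now average over the order and apply Lemma 4. $\square$

Our next goal is to remove the factor $q-1$. In Sections 3–7, $n$ is sufficiently large and
$$r=n^{1/100},\qquad p=r/d,\qquad \sigma=r^{-10},\qquad \tau=r^{-3},\qquad q\le2^{\sqrt r}.$$
The condition on $q$ is automatic for $h=2$. A *$p$-random subset* of a set contains each element independently with probability $p$.

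## 3. Cubical colors and holes

Let $c\neq f(x)$ and $\alpha\ne c$ be colors. Call $S\subseteq M_f(x,c)$ *$\alpha$-alternating* if, for every nonempty $T\subseteq S$,
$$f(x^T)=\begin{cases}c,&|T|\text{ odd},\\ \alpha,&|T|\text{ even}.\end{cases}$$
Such a set suggests that $f(x)=\alpha$, but the definition does not require this. Let $\lambda_f(x,c,\alpha)$ be the probability that a $p$-random subset of $M_f(x,c)$ is $\alpha$-alternating.

- The color $c$ is *cubical at $x$* if $\lambda_f(x,c,f(x))\ge0.9$.
- The vertex $x$ is a *hole* of $f$ if $\lambda_f(x,c,\alpha)\ge0.7$ for some $c,\alpha$ such that $c,\alpha,f(x)$ are distinct.

Neither notion depends on the order.

**Lemma 6.** Every coloring has at most $7q\,2^{-r/2}|V|$ holes.

*Proof.* Give a set $S$ of moves the weight $p^{|S|}(1-p)^{d-|S|}$. The triples $(y,c,S)$ with $c\neq f(y)$ and $S\subseteq M_f(y,c)$ have total weight at most $q|V|$.

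For each hole $x$, fix a witnessing pair $(c,\alpha)$. By Chebyshev's inequality, the $\alpha$-alternating sets $S$ with $|S|\ge r/2$ have total weight at least $0.6$. Each such $S$ has at least $2^{r/2-2}$ nonempty subsets $T$ of even size.

For such a $T$, the vertex $y=x^T$ satisfies $f(y)=\alpha$ and $S\subseteq M_f(y,c)$. The triple $(y,c,S)$ determines $x$, and hence $T$. Indeed, $x$ is the only vertex $y^U$, with $U\subseteq S$ of even size, whose color differs from $f(y)$.

Thus the holes account for disjoint collections of triples, each of weight at least $0.6\cdot2^{r/2-2}$. The bound follows. $\square$

To show that a color is cubical, we will use the fact that a Boolean function of low sensitivity is usually constant on a small random subcube. Related results appear in [2]. We need a local version.

**Lemma 7.** Let $\varphi$ be a $\{0,1\}$-valued function on the subsets of size at most $R$ of a finite set $D$. Suppose that, whenever $|T|\le R-1$, at most $t$ elements $e$ satisfy $\varphi(T\cup\{e\})\ne\varphi(T)$. Then a $p$-random set $S\subseteq D$ satisfies
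$$\mathbb P\big(|S|\le R\text{ and $\varphi$ is not constant on the subsets of }S\big)\le2Rtp.$$

*Proof.* Call an event *decreasing* if it is preserved by deleting elements. A $p$-random set conditioned on a decreasing event contains any given element with probability at most $p$. To see this, condition on the status of all other elements.

Fix $T$ with $|T|\le R$. Condition on $T\subseteq S$ and on any decreasing event for $S\setminus T$. We claim that, under this conditioning,
$$\mathbb P\big(|S|\le R,\ \varphi(S)\ne\varphi(T)\big)\le Rtp. \tag{3}$$
Order $D$, and add the elements $e_1<e_2<\cdots$ of $S\setminus T$ to $T$ one at a time. Given $e_1,\dots,e_j$, the part of $S\setminus T$ after $e_j$ is again a $p$-random set conditioned on a decreasing event. So the next step changes $\varphi$ with probability at most $tp$. At most $R$ steps are relevant, which proves (3).

Taking $T=\varnothing$ gives $\mathbb P(|S|\le R,\ \varphi(S)\ne\varphi(\varnothing))\le Rtp$.

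Now list the sets $T_1,T_2,\dots$ on which $\varphi$ differs from $\varphi(\varnothing)$. The event that $T_i$ is the first listed set contained in $S$ has the form allowed in (3). Summing over $i$ gives
$$\mathbb P\big(|S|\le R,\ S\text{ contains some }T_i,\ \varphi(S)=\varphi(\varnothing)\big)\le Rtp .$$
Adding the two bounds proves the lemma. $\square$

## 4. Regular orders

In this section we fix a coloring $f$, a vertex $x$, and a color $b\ne a=f(x)$. We write $M=M_f(x,b)$.

### Notions that do not depend on the order

A vertex is *near* if its Hamming distance from $x$ is at most $5r$. A color $c\ne f(y)$ is *parallel at $y$* if
$$|M_f(y,c)\cap M|\ge d-\sigma n .$$
Since $2\sigma n<d$, any two subsets of $M$ of this size intersect. This has two consequences.

- **(P1)** At most one color is parallel at any vertex.
- **(P2)** Adjacent vertices $y,y'$ cannot have the same parallel color $c$. Otherwise a common move would send them to adjacent vertices of color $c$.

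Let $N$ be the set of moves $m$ at $x$ such that $a$ is parallel at $x^m$. By $(*)$ and (P2), these moves are pairwise disjoint. In particular, $|N|\le d$.

For $y=x^T$ with $T\subseteq M$, and colors $\alpha,\beta$, put
$$W(y,\alpha,\beta)=\{e\in M:\ f(y^e)=\beta\text{ and $\alpha$ is parallel at }y^e\}.$$

### Notions that depend on the order

For $0<s\le1$, a coordinate $i$ is *$s$-high* if $\rho_i\le s$. A move is *$s$-high* if its support contains an $s$-high coordinate. A vertex is *$s$-low* if it agrees with $x$ on all $s$-high coordinates.

Put $\theta=1/3$ for $h=1$ and $\theta=1/6$ for $h=2$. Let $\lambda_f^-(x,c,\alpha)$ be the probability that a $(p/\theta)$-random subset of the down moves in $M_f(x,c)$ is $\alpha$-alternating.

Applying a nonempty set of disjoint down moves to $x$ gives a vertex before $x$. Therefore $\lambda^-_f(x,c,\alpha)$ is determined by the order and the values of $f$ before $x$.

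The order is *regular for $(f,x,b)$* if the following five conditions hold.

- **(R0)** At most $2\sigma n$ coordinates are $\sigma$-high, and at most $2\tau n$ are $\tau$-high.
- **(R1)** If $y$ is near and $\sigma$-low, and $c\ne f(y)$ is not parallel at $y$, then $y$ has a neighbor of color $c$ before $x$.
- **(R2)** If $|N\setminus M|\ge18\sigma n$, then more than $2\sigma n$ moves of $N$ are down.
- **(R3)** Let $y=x^T$, with $T\subseteq M$, be near and $\tau$-low. Suppose $\alpha\neq f(y)$ and $|W(y,\alpha,\beta)|\ge\tau n$. Then, for more than $30\sigma n$ moves $e\in W(y,\alpha,\beta)$, the vertex $y^e$ has a neighbor of color $\alpha$ before $x$.
- **(R4)** $|\lambda^-_f(x,c,\alpha)-\lambda_f(x,c,\alpha)|\le0.1$ for all $c\notin\{a,b\}$ and $\alpha\ne c$.

**Lemma 8.** Conditional on $A(f,x,b)$, the order is regular for $(f,x,b)$ with probability at least $1-\exp(-n^{0.1})$.

*Proof.* All probabilities in this proof are conditional on $A(f,x,b)$. Call the supports of the moves in $M$ *blocks*. The random data in different blocks are independent, and the priorities are still independent and uniform.

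We use the bounded differences inequality [8]. If $Z$ is a function of $d$ independent variables, and changing one variable changes $Z$ by at most $\kappa$, then
$$\mathbb P(|Z-\mathbb EZ|\ge t)\le2\exp\big(-2t^2/(d\kappa^2)\big).$$
Put $\eta=2\exp(-n^{0.2}/2)$. Taking $\kappa=2$ and $t=n^{0.6}$ shows that each part of (R0) fails with probability at most $\eta$.

*Foreign moves.* Call a move at $x$ *foreign* if it is not in $M$. We compute the probability that a foreign move is both $s$-high and down.

For $h=1$, it is $s/3$. Indeed, given that $x_i$ precedes one specified symbol, another specified symbol precedes $x_i$ with probability $1/3$.

For $h=2$, the two coordinates of a foreign move lie in different blocks. Its leader must be $s$-high, must be the follower in its own block, and must be negative. The probability is
$$2\cdot\frac12\int_0^s\rho(1-\rho)\,d\rho=\frac{s^2}2-\frac{s^3}3 .$$

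In both cases the probability is at least $s^2/6$, and it equals $\theta$ when $s=1$.

Now let $L$ be a fixed set of pairwise disjoint foreign moves. Each block meets at most two of them. So, with probability at least $1-\eta$,
$$\#\{m\in L: m\text{ is $s$-high and down}\}\ge s^2|L|/6-n^{0.6}. \tag{4}$$
We combine this with a direct consequence of the definition of the order:
$$\text{if $y$ is $s$-low and agrees with $x$ on the support of an $s$-high down move $m$, then $y^m\prec x$.} \tag{5}$$

*Condition (R1).* Fix a near vertex $y$ and a color $c\ne f(y)$ that is not parallel at $y$. More than $\sigma n$ moves of $M_f(y,c)$ lie outside $M$. Discard the at most $5r$ of them that involve a coordinate where $y$ and $x$ differ. Apply (4) to the rest with $s=\sigma$. The right side is positive because $\sigma^3n=n^{0.7}$. If $y$ is $\sigma$-low, (5) gives the required neighbor.

*Condition (R2).* Apply (4) to $L=N\setminus M$ with $s=1$.

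*Condition (R3).* Fix $y,\alpha,\beta$ with $y$ near, $\alpha\ne f(y)$ and $|W|\ge\tau n$, where $W=W(y,\alpha,\beta)$. No move of $W$ belongs to $M_f(y,\alpha)$, because a color parallel at $y^e$ differs from $f(y^e)$.

The supports of the moves in $M_f(y,\alpha)$ partition $[n]$, so at least $|W|$ of these moves meet a move of $W$. None of them is in $M$, since the moves of $M$ are disjoint. Discard the at most $5r$ that involve a coordinate where $y$ and $x$ differ, and apply (4) with $s=\tau$. Since $\tau^3n=n^{0.91}$ and $\sigma n=n^{0.9}$, more than $60\sigma n$ of the remaining moves $m$ are $\tau$-high and down.

If $y$ is $\tau$-low, each corresponding vertex $y^m$ precedes $x$ by (5). It has color $\alpha$, and by $(*)$ it is adjacent to $y^e$ for some $e\in W$ that meets $m$. Each $e$ meets at most two of the moves $m$, so more than $30\sigma n$ moves $e$ arise.

*Condition (R4).* For $c\notin\{a,b\}$, all moves of $M_f(x,c)$ are foreign. Let $S'$ be a $(p/\theta)$-random subset of them, independent of the order.

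With probability at least $1-d(p/\theta)^2$, no two moves of $S'$ meet a common block. In that case they are down independently, each with probability $\theta$. On the other hand, keeping each element of $S'$ independently with probability $\theta$ produces a $p$-random set. Therefore
$$|\mathbb E\lambda^-_f(x,c,\alpha)-\lambda_f(x,c,\alpha)|\le d(p/\theta)^2\le0.05 .$$
Changing the data in one block changes $\lambda^-_f(x,c,\alpha)$ by at most $2p/\theta$. So it deviates from its mean by $0.05$ or more with probability at most $2\exp(-\Omega(n/r^2))\le\eta$.

*Union bound.* There are at most $(nq)^{5r}$ near vertices. We have therefore used $\exp(O(r^{3/2}))$ estimates, each failing with probability at most $\eta$. The lemma follows. $\square$

## 5. The first difference between two colorings

**Lemma 9.** Suppose colorings $f$ and $g$ agree before $x$, and $f(x)=a\ne b=g(x)$. If the order is regular for both $(f,x,b)$ and $(g,x,a)$, then $b$ is cubical at $x$ for $f$.

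*Proof.* Put $M=M_f(x,b)$ and $M'=M_g(x,a)$. As in Lemma 4, all moves in both sets are up. We write "$f$-parallel" and "$g$-parallel" for the notions of Section 4 attached to $(f,x,b)$ and $(g,x,a)$.

Since $f$ and $g$ are proper and agree before $x$, condition (R1) gives:

> $(\dagger)$ If $y$ is near and $\sigma$-low and $f(y)\ne g(y)$, then $g(y)$ is $f$-parallel at $y$, and $f(y)$ is $g$-parallel at $y$.

**Step 1: $M$ and $M'$ nearly coincide.** By (R0), at least $d-2\sigma n$ moves $m\in M'$ are not $\sigma$-high. For each of them, $g(x^m)=a\ne f(x^m)$, so $m\in N$ by $(\dagger)$.

These moves are up and $|N|\le d$, so $N$ has at most $2\sigma n$ down moves. By (R2), $|N\setminus M|<18\sigma n$.

Let $D_0$ be the set of moves in $M\cap M'$ that are not $\sigma$-high. Let $D\subseteq D_0$ consist of those that are not $\tau$-high. We have shown that
$$|D_0|\ge d-20\sigma n,\qquad\text{and hence}\qquad |D|\ge d-3\tau n .$$

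Call $T\subseteq D_0$ *swapped* if $(f(x^T),g(x^T))$ equals $(a,b)$ when $|T|$ is even, and $(b,a)$ when $|T|$ is odd. The empty set is swapped. Below, $T+e$ denotes the symmetric difference of $T$ and $\{e\}$.

**Step 2: if $T\subseteq D_0$ is swapped and $|T|\le2r+1$, then $T+e$ is swapped for all but at most $2\sigma n$ moves $e\in D_0$.**

The vertex $y=x^T$ is near and $\sigma$-low. By $(\dagger)$, the set $M_f(y,g(y))$ contains all but at most $\sigma n$ moves of $M$. Likewise, $M_g(y,f(y))$ contains all but at most $\sigma n$ moves of $M'$. If $e\in D_0$ lies in both sets, then $T+e$ is swapped.

**Step 3: if $T\subseteq D$ is not swapped and $|T|\le2r$, then $T+e$ is swapped for fewer than $\tau n$ moves $e\in D_0$.**

Put $y=x^T$, which is near and $\tau$-low. Let $(\alpha,\beta)$ be the pair of colors that $y$ would have if $T$ were swapped. By the symmetry between $f$ and $g$, we may assume $f(y)\ne\alpha$.

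Suppose that $T+e$ is swapped for at least $\tau n$ moves $e\in D_0$, and let $e_0$ be one of them. Each of these moves satisfies $f(y^e)=\beta$ and $g(y^e)=\alpha$. By $(\dagger)$, they all lie in $W=W(y,\alpha,\beta)$, so $|W|\ge\tau n$.

By (R3), for more than $30\sigma n$ moves $e\in W$, the vertex $y^e$ has a neighbor of color $\alpha$ before $x$. For these moves $g(y^e)\ne\alpha$. More than $10\sigma n$ of them lie in $D_0$; let $Z$ be the set of these.

For $e\in Z$, the only $f$-parallel color at $y^e$ is $\alpha$, by (P1). So $(\dagger)$ forces $g(y^e)=f(y^e)=\beta$.

Applying Step 2 to $T+e_0$, we find $e\in Z$ such that $T+e_0+e$ is swapped. Then $g$ gives the color $\beta$ to both $x^{T+e_0+e}$ and its neighbor $y^e$. This is a contradiction.

**Step 4: conclusion.** Let $S$ be a $p$-random subset of $M$. By Steps 2 and 3, Lemma 7 applies to the indicator of being swapped, with ground set $D$, $R=2r$ and $t=\tau n$. Thus $S\subseteq D$ and all subsets of $S$ are swapped, except with probability at most
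$$\mathbb P(S\not\subseteq D)+\mathbb P(|S|>2r)+4r\tau np\ \le\ \frac6{r^2}+\frac1r+\frac8r\ <\ 0.1 .$$
Every such $S$ is $a$-alternating for $f$. Hence $\lambda_f(x,b,a)\ge0.9$. $\square$

Given the order, call $x$ *exceptional for $f$* if there is a color $b\neq f(x)$ such that $A(f,x,b)$ holds and at least one of the following is true:

- $x$ is a hole of $f$;
- the order is not regular for $(f,x,b)$.

By Lemmas 6 and 8, the expected number of exceptional vertices of any coloring is at most
$$q\,2^{-d}|V|\big(7q2^{-r/2}+\exp(-n^{0.1})\big)\le8q^2\,2^{-r/2}\,2^{-d}|V|. \tag{6}$$

**Lemma 10.** Suppose $x$ is the first vertex where colorings $f$ and $g$ differ, and $x$ is exceptional for neither. Then $g(x)$ is the unique cubical color at $x$ for $f$.

*Proof.* Put $a=f(x)$ and $b=g(x)$. Both $A(f,x,b)$ and $A(g,x,a)$ hold. So the order is regular for both triples, and $x$ is not a hole of $g$. By Lemma 9, $b$ is cubical at $x$ for $f$.

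Suppose that $c\notin\{a,b\}$ is also cubical at $x$ for $f$. Since $f$ and $g$ agree before $x$, two applications of (R4) give
$$\lambda_g(x,c,a)\ge\lambda_g^-(x,c,a)-0.1=\lambda_f^-(x,c,a)-0.1\ge\lambda_f(x,c,a)-0.2\ge0.7 .$$
The colors $c$, $a$ and $g(x)$ are distinct, so $x$ is a hole of $g$. This is a contradiction. $\square$

## 6. Proofs of Theorems 1 and 2

Let $U(f)$ be the set of vertices at which $f$ has exactly one cubical color, and denote that color by $b_f(x)$.

**Proposition 11.** For each of the three families,
$$\log|\mathcal F|\le\frac1{|\mathcal F|}\sum_{f\in\mathcal F}\ \sum_{x\in U(f)}\mathbb P\big((x,b_f(x))\text{ is open for }f\big)+2^{-r/3}\,2^{-d}|V| .$$

*Proof.* Fix the order. We encode $f$ in two stages.

First, list the pairs $(x,f(x))$ for all vertices $x$ exceptional for $f$. Precede each entry by a 1 and end the list with a 0. Each entry takes at most $2+\log(q|V|)\le n^2$ bits.

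Second, scan $V$ in order. At a vertex $x$, consider all $g\in\mathcal F$ that have the same list as $f$ and agree with $f$ before $x$. The decoder knows this set. If all its members have the same color at $x$, write nothing.

Otherwise $x$ is not on the list, so it is exceptional for none of these colorings. By Lemma 10, $x\in U(f)$, and the only colors that occur at $x$ are $f(x)$ and $b_f(x)$. In particular, $(x,b_f(x))$ is open for $f$. Write one bit to say whether $f(x)$ is the smaller or the larger of the two colors.

This encoding is prefix-free. Average its length over $f$ and over the order. The second stage contributes at most the first term in the proposition. By (6), the first stage contributes at most
$$1+8n^2q^2\,2^{-r/2}\,2^{-d}|V|\le2^{-r/3}\,2^{-d}|V| .$$
Here we used $q\le2^{\sqrt r}$ and $2^{-d}|V|\ge2^{n/2-1}$. $\square$

By Lemma 4, every probability in Proposition 11 is at most $\pi$. Also $2^{-d}\le n\pi$ and $\varepsilon_n=2^{-\sqrt r}$. Therefore
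$$\log|\mathcal F|\le\big(1+n2^{-r/3}\big)\pi|V|\le(1+\varepsilon_n)\pi|V| .$$
Together with (2) and Proposition 5, this proves Theorems 1 and 2. For partitions, forgetting the order of the parts changes the logarithm by only $\log n!$. $\square$

## 7. Typical structure

We now show that a single wrongly colored vertex, anywhere in the cube, noticeably lowers the probability of being open.

**Lemma 12.** Let $f\in\mathcal F$ and $b\ne f(x)$. If $\{x^T:T\subseteq M_f(x,b)\}$ is not a switch, then
$$\mathbb P\big((x,b)\text{ is open for }f\big)\le\pi-(nq)^{-4}2^{-d}.$$

*Proof.* Put $a=f(x)$. Call $T\subseteq M_f(x,b)$ *right* if $f(x^T)$ equals $a$ when $|T|$ is even, and $b$ when $|T|$ is odd.

Choose an inclusion-minimal set $T$ that is not right. Then $|T|\ge2$, and we fix distinct moves $e_1,e_2\in T$. For $\mathcal F_{\rm code}$, identity (1) shows that adding or removing the move $\{a,b\}$ does not affect whether a set is right. So in that case $\{a,b\}\notin T$.

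Let $G$ be the event that $A(f,x,b)$ holds and the order begins as follows.

- For $\mathcal F_{\rm Lat}$, the two most significant coordinates are those of $e_1$ and $e_2$, in that order. In each of them, the symbol of $x$ is last but one, and its image under the move is last.
- For $\mathcal F_{\rm part}$, write $e_j=\{u_j,v_j\}$. The most significant coordinates are $u_1,v_1,u_2,v_2$, in that order. The $u_j$ are positive and the $v_j$ are negative.
- For $\mathcal F_{\rm code}$, the same four coordinates, with the same signs, are preceded by $a$ and $b$, both positive.

In each case $G\subseteq E$ and $\mathbb P(G\mid A)\ge(nq)^{-4}$. By Lemma 4, it suffices to show that $(x,b)$ is not open under $G$. Suppose it is open, with witness $g$.

**Claim.** Let $y=x^S$ with $S\subseteq T\setminus\{e_1\}$ and $f(y)\ne g(y)$. Let $J$ be either $M_f(y,g(y))$ or $M_g(y,f(y))$.

1. If $e_2\notin S$, then $e_2\in J$.
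2. If $\{f(y),g(y)\}=\{a,b\}$, then $e_1\in J$.

*Proof of the claim.* Every move in $J$ leads from $y$ to a vertex where $f$ and $g$ differ. So no move in $J$ leads from $y$ to a vertex before $x$.

For $\mathcal F_{\rm Lat}$, this leaves $e_1$ as the only possible move in its coordinate. The same holds for $e_2$ when $e_2\notin S$.

For $\mathcal F_{\rm part}$, it forces $J$ to pair $v_1$ with a more significant coordinate, which must be $u_1$. When $e_2\notin S$, it then forces $J$ to pair $v_2$ with $u_2$.

For $\mathcal F_{\rm code}$, we first note that $f(y),g(y)\in\{a,b,u_1\}$. Indeed, every other coordinate belongs to a move with leader $v_1$. Such a move leads from $y$ to a vertex before $x$, so by $(**)$ it contains neither $f(y)$ nor $g(y)$.

By $(**)$ again, $J$ contains the move $\{f(y),g(y)\}$. So $J$ must pair $v_1$ with the remaining element of $\{a,b,u_1\}$, which proves part 2. When $e_2\notin S$, the only partner left for $v_2$ is $u_2$, which proves part 1. The claim follows.

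Use the word *swapped* as in Lemma 9, now for subsets of $T$. We show by induction on $|S|$ that every $S\subseteq T\setminus\{e_1,e_2\}$ is swapped. This holds for $S=\varnothing$.

A nonempty such $S$ is right, by the minimality of $T$. By induction, $y=x^S$ has a neighbor whose $g$-color is $f(y)$, so $g(y)\neq f(y)$. Part 1 of the claim gives $g(y)=f(y^{e_2})$. Since $S\cup\{e_2\}$ is also right, $S$ is swapped.

In particular, $T\setminus\{e_1,e_2\}$ is swapped. By part 1, so is $T\setminus\{e_1\}$. By part 2, so is $T$. Hence $T$ is right, a contradiction. $\square$

**Proof of Theorem 3.** Call $x$ *good* for $f$ if $x\in U(f)$ and the cube determined by $(x,b_f(x))$ is a switch. Every switch through $x$ is determined by its other color, and that color is cubical at $x$. So a good vertex lies in exactly one switch.

Let $\zeta$ be the average, over $f\in\mathcal F$, of the fraction of vertices that are not good. By Lemma 12, such a vertex contributes at most $\pi-(nq)^{-4}2^{-d}$ to the inner sum in Proposition 11. Using (2), we obtain
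$$\pi|V|\le\log|\mathcal F|\le\pi|V|-\zeta(nq)^{-4}2^{-d}|V|+2^{-r/3}2^{-d}|V| .$$
Hence $\zeta\le(nq)^42^{-r/3}\le\varepsilon_n^2$. By Markov's inequality, with probability at least $1-\varepsilon_n$, all but an $\varepsilon_n$-fraction of the vertices lie in exactly one switch.

For Latin hypercubes, the switches are exactly the subcubes of order 2. This proves part 2.

For $f=f_C$, let $z$ be the codeword nearest to $x$, and let $M$ be a partition of the coordinates into pairs. By (1), the cube $\{x^T:T\subseteq M\}$ is a switch exactly when $z^T\in C$ for all $T\subseteq M$ of even size. So the switches through $x$ correspond bijectively to the linear components through $z$. Every codeword is nearest to exactly $n$ vertices of $V$, and part 1 follows. $\square$

## 8. Perfect codes over other alphabets

The random order also gives a square-root bound over every alphabet. We do not claim that it is sharp for $k>2$.

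**Proposition 13.** For every $k\ge2$, the number of perfect single-error-correcting codes in $[k]^n$ is at most $2^{L}$, where $L=1+(2+n\log k)\,k^{(n+1)/2}$.

*Proof.* Order $[k]^n$ as in Section 2. For a perfect code $C$, let $D$ be the set of non-codewords that precede all codewords within distance 2 of them. The set $D$ determines $C$: scan the words in order, and accept a word exactly when it is not in $D$ and no previously accepted word is within distance 2.

A non-codeword $x$ has exactly $(n-1)(k-1)/2$ codewords at distance 2. No two of them change the same coordinate of $x$ to the same symbol. Fix the priorities, and let $j_i\le k-1$ be the number of these codewords whose most significant difference from $x$ is at coordinate $i$. The probability that all of them follow $x$ is
$$\prod_i\frac1{j_i+1}\le\prod_i k^{-j_i/(k-1)}=k^{-(n-1)/2}.$$
Here we used $j+1\ge k^{j/(k-1)}$ for $0\le j\le k-1$, which holds by convexity.

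Thus $\mathbb E|D|\le k^{(n+1)/2}$. Listing $D$ as in Proposition 11 gives a prefix-free encoding of expected length at most $L$. $\square$
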